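# Global existence and decoupled asymptotics for two-dimensional internal waves without surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the full Euler system for two infinitely deep, stably stratified fluids, in horizontal dimension one and without surface tension. The Kelvin–Helmholtz instability makes its Cauchy problem ill-posed. We prove that, nevertheless, every small initial datum which is analytic in a conical neighbourhood of the real axis generates a global analytic solution, decaying like $t^{-1/2}$. We then show that the flow separates into two counterpropagating waves, each governed for all large times by an explicit scalar law with a logarithmic phase correction. The results are uniform in the density ratio.

## 1. Introduction

### 1.1 Motivation

This paper concerns gravity waves on the interface $z=\zeta(t,x)$ between two perfect fluids in potential flow. The upper fluid has density $\rho_1$ and potential $\phi_1$, and the lower one has density $\rho_2\ge\rho_1$ and potential $\phi_2$. Both are infinitely deep and at rest at infinity. We normalize $\rho_1+\rho_2=1$, write $A=\rho_2-\rho_1$, and choose units in which the reduced gravity is one. Thus $A=1$ is the water wave problem and $A=0$ is the Boussinesq limit. With $\partial=\partial_x$, set
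$$\psi=(\rho_2\phi_2-\rho_1\phi_1)|_{z=\zeta},\quad v=\partial\psi,\quad \alpha=\partial\zeta,\quad V_i=\partial(\phi_i|_{z=\zeta}),\quad w=(\partial_z\phi_i-\alpha\,\partial\phi_i)|_{z=\zeta},$$
where $w$ does not depend on $i$. The *full Euler system* [4, 11] reads
$$\partial_t\zeta=w,\qquad \partial_t\psi+\zeta+p=0,\qquad p=\frac{\rho_2V_2^2-\rho_1V_1^2-Aw^2-2\alpha vw}{2(1+\alpha^2)}.\tag{1.1}$$

In shallow water, Duchêne [11] approximates such flows by two counterpropagating waves, each solving a scalar equation, and justifies this in the sense of consistency. Two issues are raised there and left aside. One is the existence of the exact solutions with which the models should be compared. For this, [11] refers to Lannes [20], whose theory needs surface tension. The other is the behaviour at very long times, when dispersion should dominate.

Both issues lead to the Kelvin–Helmholtz instability. When $A<1$, system (1.1) is ill-posed in Sobolev spaces [13], and regular solutions with nonvanishing shear are necessarily analytic [18]. Analytic data give local solutions by the Cauchy–Kovalevskaya theorem [23, 24]. The global solutions of Duchon–Robert and Caflisch–Orellana [12, 6] (see also [3]) perturb a uniform shear and have their growing modes removed, so that only half of the data can be prescribed.

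For $A=1$ the problem is well-posed. After the almost global result of Wu [25], small localized waves were shown to be global by Ionescu–Pusateri [17], Alazard–Delort [2] and Ifrim–Tataru [16]. These proofs rest on Sobolev energy estimates, which are false when $A<1$. In analytic classes, Alazard–Burq–Zuily [1] obtain a lifespan $\varepsilon^{-1}$ for periodic water waves of size $\varepsilon$. Long time results for vortex sheets are known in the presence of a stabilizing force, such as surface tension [21] or a magnetic field [7]. We know of no global result for the Cauchy problem (1.1) with $A<1$.

There is a good reason to doubt that one exists. A shear $V$ consumes the radius of analyticity at a rate proportional to $|V|$. In horizontal dimension one, $V$ decays at best like $t^{-1/2}$, which is far from integrable. The question is therefore: *do small internal waves survive the Kelvin–Helmholtz instability for all time, and do they decouple?*

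### 1.2 Main results and outline of the paper

We answer both questions positively. Let $\Lambda=|D|^{1/2}$, $\hat f(\xi)=\int e^{-ix\xi}f\,dx$ and $u=\zeta+i\Lambda\psi$. Then (1.1) becomes
$$\partial_tu+i\Lambda u=\mathcal N:=(w-|D|\psi)-i\Lambda p.\tag{1.2}$$

**Theorem 1.1 (Global existence).** *Let $\sigma>0$. There exist $\varepsilon_0,C>0$ such that the following holds for all $A\in[0,1]$ and $\varepsilon\le\varepsilon_0$. If $u^0=\zeta^0+i\Lambda\psi^0$ satisfies*
$$\sum_{m,n\ge0}\frac{\sigma^{m+n}}{m!\,n!}\,\|\partial^m(x\partial)^nu^0\|_{L^2}\le\varepsilon,\tag{1.3}$$
*then (1.1) has a solution $u\in C^1([0,\infty);H^\infty)$ with $u(0)=u^0$. The function $u(t)$ is holomorphic in the strip $|\operatorname{Im}x|<C^{-1}\langle t\rangle^{-1/100}$, and*
$$\|(\zeta,\alpha,v,w)(t)\|_{L^\infty}\le C\varepsilon\langle t\rangle^{-1/2}.$$
*The solution is unique among those which, locally in time, are continuous with values in $e^{-s|D|}L^2$ for some $s>0$.*

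**Theorem 1.2 (Decoupled asymptotics).** *Let $\kappa=(1+A^2)/(2\pi)$. There exist $c>0$ and a function $W$ with*
$$\sup_\xi|\xi|^{3/4}\langle\xi\rangle^2|W(\xi)-\hat u^0(\xi)|\le C\varepsilon^{1+c},$$
*such that, uniformly for $t\ge1$ and $x\neq0$, with $\xi=t^2/(4x|x|)$,*
$$u(t,x)=\sqrt{\frac2{\pi t}}\,|\xi|^{3/4}W(\xi)\exp i\Big(\frac\pi4-\frac{t^2}{4|x|}-\kappa\,\xi^4|W(\xi)|^2\log t\Big)+O(\varepsilon t^{-1/2-c}).$$

The right-going wave ($\xi>0$) and the left-going wave ($\xi<0$) are thus described separately by the scalar equation $i\partial_t\Gamma=\kappa t^{-1}\xi^4|\Gamma|^2\Gamma$. In particular, the decay rate in Theorem 1.1 is sharp.

**Remark 1.3.** Condition (1.3) defines a ball in a Banach space, and places no constraint on the unstable modes. By Cauchy's estimates it holds, up to a constant and for small $\sigma$, when $\zeta^0,\psi^0$ are holomorphic in $\{|\operatorname{Im}x|<a(1+|\operatorname{Re}x|)\}$ and bounded there by $\varepsilon\langle x\rangle^{-b}$, for some $a>0$ and $b>1/2$. Examples are the humps $\varepsilon e^{-x^2}$ and $\varepsilon(1+10x^2)^{-1/3}$ released from rest.

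**Remark 1.4.** Infinite depth is essential to our proof, which uses the scaling symmetry. We make no claim about the shallow regimes of [11].

**Strategy of the proof.** We measure analyticity with respect to both $\partial$ and the scaling field $S=t\partial_t+2x\partial$, with a slowly shrinking radius. Near the origin the shear decays at an integrable rate. Far from the origin the shear is larger, but $\partial=(S-t\partial_t)/2x$, so that a lost derivative costs only $|x|^{-1}S$. In both regions the Cauchy–Kovalevskaya loss is integrable in time. This controls the highest derivatives up to a small power of $t$. That power is then removed by an asymptotic equation, which we solve in the same analytic class.

Several tools are borrowed. Power series in a scaling field appear in [5], and the exchange of $\partial$ for $S$ goes back to [19]. Our normal form is the water wave one of [8], multiplied by $A$. Section 5 adapts ideas from [14, 16, 17].

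**Outline of the paper.** Section 2 describes the nonlinearity. Section 3 introduces the norms and reduces Theorem 1.1 to an a priori estimate. Section 4 controls the Kelvin–Helmholtz instability. Section 5 derives the asymptotic equation and completes the proofs.

## 2. The full Euler system in multilinear form

Let $H$ be the Hilbert transform, so that $H\partial=|D|$, and let $\Pi_\pm=(1\pm iH)/2$. We fix an even smooth function $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

### 2.1 Expansion of the nonlinearity

Write $V_2=b+g$ and $V_1=b-g$. The Biot–Savart law gives
$$w+ib=\mathcal Kg:=\frac1\pi\,\mathrm{p.v.}\!\int\frac{(1+i\alpha(x))\,g(y)\,dy}{x-y+i(\zeta(x)-\zeta(y))},$$
and the definitions of $v$ and $p$ become
$$v=g+Ab,\qquad p=\frac{A(b^2+g^2-w^2)+2bg-2\alpha vw}{2(1+\alpha^2)}.\tag{2.1}$$
We expand $\mathcal K$ in two ways. First, $\mathcal K=(1+i\alpha)\sum_n(-i)^nC_n(\alpha,\dots,\alpha)$, with the Calderón commutators
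$$C_n(\alpha_1,\dots,\alpha_n)g=\frac1\pi\,\mathrm{p.v.}\!\int q_1\cdots q_n\,g(x-h)\frac{dh}h,\qquad q_j=\int_0^1\alpha_j(x-sh)\,ds.\tag{2.2}$$
Second, the kernel of $\mathcal K$ is the $x$-derivative of a logarithm. Hence, degree by degree,
$$\mathcal Kg=Hg+\sum_{n\ge1}\frac{i^n}{n!}\,\partial\sum_{j=0}^n(-1)^j\binom nj\zeta^{n-j}\partial^{n-1}H(\zeta^jg).\tag{2.3}$$
Solving $g=v-A\operatorname{Im}\mathcal Kg$ by iteration gives $w=\sum_{d\ge1}w^{(d)}$ and $p=\sum_{d\ge2}p^{(d)}$, where $d$ is the degree in $(\zeta,v)$. The first terms are $w^{(1)}=Hv$ and
$$w^{(2)}=-A\big(|D|(\zeta Hv)+\partial(\zeta v)\big)=-A\partial[H,\zeta]Hv,\qquad p^{(2)}=\tfrac A2\big(v^2-(Hv)^2\big).\tag{2.4}$$
We regard $w^{(d)}$ and $p^{(d)}$ as $d$-linear operators, symmetrized in arguments of the same type. In each multilinear estimate, one argument $f$ is *distinguished* and the others are denoted by $f_j$. Any argument may be the distinguished one. Set $X=W^{2,20}(\mathbb R)$.

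**Lemma 2.1.** *View $w^{(d)}$ and $p^{(d)}$ as operators in $\alpha$ and $v$. For $Y\in\{L^2,H^{1/2},H^1,X\}$,*
$$\|w^{(d)}\|_Y+\|p^{(d)}\|_Y\le C^d\|f\|_Y\prod\|f_j\|_X .$$

*Proof.* These operators are built from products and the $C_n$ by convergent power series, so it suffices to treat $C_n$. We claim that its $L^q$ norm, for $q\in\{2,20\}$, is at most $C^{n+1}\|f\|_{L^q}\prod\|f_j\|_{W^{1,20}}$. The lemma follows from this claim by the Leibniz rule and, for $H^{1/2}$, by interpolation.

The distinguished factor in (2.2) is bounded in $L^q_x$, uniformly in $h$. For $|h|\le1$, replace the other factors by their values at $h=0$. The error gains $|h|^{1/2}$, and the main term is an average of truncated Hilbert transforms of $f$. For $|h|\ge1$, any undistinguished $q_j$ is bounded by $|h|^{-1/20}\|\alpha_j\|_{L^{20}}$, which makes the integral converge. If there is no such factor, then either $n=0$ and the claim is classical, or $n=1$ and $f=\alpha_1$. In the last case, bound $q_1$ by the maximal function of $\alpha_1$ and use $\int_{|h|\ge1}|g(x-h)||h|^{-1}dh\lesssim\|g\|_{L^{20}}$. ∎

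### 2.2 Terms of low degree

A *tree* is an expression built from the *leaves* $\zeta,H\zeta,v,Hv$ by taking products and applying $\partial$ and $|D|$. We call $v$ and $Hv$ *velocity leaves*. Induction on $d$ in (2.1) and (2.3) shows that, for $d\ge2$:

- $g^{(d)}$, $b^{(d)}$, $w^{(d)}$ and their Hilbert transforms are linear combinations of terms $\partial T$ and $|D|T$, where $T$ is a tree with one velocity leaf;
- $p^{(d)}$ is a linear combination of products $T_1T_2\alpha^j$, where each of the trees $T_1,T_2$ has one velocity leaf.

Only finitely many trees will occur, all of degree at most six. In the next lemma their leaves are independent functions.

**Lemma 2.2.** *There is an integer $r\ge3$ with the following property. Put $\mathcal P_s=\prod\|f_j\|_{W^{s+r,\infty}}$. For these trees, for $s\in\mathbb N$, $\lambda>0$ and $R\ge1$,*
$$\|T\|_{W^{s+2,\infty}}\lesssim\mathcal P_s\|f\|_{W^{s+r,\infty}},\qquad \|T\|_{H^2}\lesssim\mathcal P_0\|f\|_{H^r},\qquad \|T\|_{H^{2-r}}\lesssim\mathcal P_0\|f\|_{L^2},\tag{2.5}$$
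$$\|T\|_{W^{s+2,\infty}(|x|\le\lambda R)}\lesssim\mathcal P_s\big(\|f\|_{W^{s+r,\infty}(|x|\le(\lambda+r)R)}+R^{-1}\|f\|_{W^{s+r,\infty}}\big).\tag{2.6}$$

*Proof.* Split the integral $|D|F=\frac1\pi\mathrm{p.v.}\int\frac{F(x)-F(y)}{(x-y)^2}dy$ at $|x-y|=1$ and at $|x-y|=R$. This gives
$$\big||D|F(x)\big|\lesssim\|F\|_{W^{2,\infty}(x-R,x+R)}+R^{-1}\|F\|_{L^\infty}.$$
Also, $|D|$ maps $H^s$ to $H^{s-1}$ for every real $s$. All four bounds follow by induction on the tree. ∎

The next lemma isolates the terms which lose derivatives. Case (iii) is the Kelvin–Helmholtz term.

**Lemma 2.3.** *Let $2\le d\le5$ and $F\in\{w^{(d)},p^{(d)}\}$. Put $J=1$ if the distinguished argument is $f=\zeta$, and $J=0$ if it is $f=v$. After enlarging $r$,*
$$F=\sum_\pm\sum_{j\le J}a_{j,\pm}\,\partial^j\Pi_\pm f+\mathcal Rf,\qquad \|\mathcal Rf\|_{H^s}\lesssim\mathcal P_s\|f\|_{L^2}\quad(s\in\mathbb N).$$
*The coefficients are linear combinations of trees in the other $d-1$ arguments. Moreover:*

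1. *(i) if $(F,f)$ is $(w^{(d)},\zeta)$ or $(p^{(d)},v)$, each of these trees has a velocity leaf;*
2. *(ii) if $(F,f)=(w^{(d)},v)$, the coefficients vanish for $d=2$;*
3. *(iii) if $(F,f)=(p^{(d)},\zeta)$, then $d\ge3$, and each of these trees is a product of two trees which both have a velocity leaf.*

*Proof.* We have $\|\partial^s[H,a]\partial^jf\|_{L^2}\lesssim\|a\|_{W^{s+j+1,\infty}}\|f\|_{L^2}$. To see this, split the kernel of $H$ with $\chi$. The near part of the commutator has the regular kernel $\chi(x-y)\frac{a(x)-a(y)}{\pi(x-y)}$. The far part of $H$ is a bounded, rapidly decreasing multiplier.

For $G=\partial^j\Pi_\pm f$ we have $|D|(aG)=\mp i\partial(aG)+\partial[H,a]G$. Induction along the tree therefore gives the decomposition, with some finite range of $j$. Now take $f=e^{\pm i\lambda x}\varphi$, with $\hat\varphi\in C_c^\infty$ and $\lambda\to\infty$. Lemma 2.1 gives $\|F\|_{L^2}=O(\lambda^J)$, so the coefficients with $j>J$ vanish. Statements (i) and (iii) follow from the structure of $w^{(d)}$ and $p^{(d)}$ described above, and (ii) follows from (2.4). ∎

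### 2.3 Normal form

Define
$$\tilde u=u+B,\qquad B=\tfrac A2|D|(H\zeta)^2+iA\Lambda H(H\zeta\,Hv).\tag{2.7}$$
The leaves of $\tilde u$ differ from those of $u$ by quadratic trees. By (2.4) and the identity $H(fHg+gHf)=Hf\,Hg-fg$, the quadratic terms cancel in the equation for $\tilde u$:
$$(\partial_t+i\Lambda)\tilde u=\tilde{\mathcal N}:=\mathcal N^{\ge3}+A|D|(H\zeta\,Hw^{\ge2})+iA\Lambda H\big(Hw^{\ge2}\,Hv-H\zeta\,|D|p\big).\tag{2.8}$$
Superscripts indicate the degrees retained. Each $\tilde{\mathcal N}^{(d)}$ is a linear combination of terms $MT$, with $T$ a tree and $M\in\{\partial,|D|,\Lambda,\Lambda H\}$. Lemma 2.1 also gives
$$\|\tilde{\mathcal N}^{(d)}\|_{H^{-1}}\le C^d\|f\|_*\prod\|f_j\|_{W^{3,20}},\qquad \|\zeta\|_*=\|\zeta\|_{H^2},\quad\|v\|_*=\|v\|_{H^1}.\tag{2.9}$$

We write $\mathcal C(u)=\tilde{\mathcal N}^{(3)}$. The following coefficient agrees with the classical frequency correction for interfacial Stokes waves [15].

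**Lemma 2.4.** *The coefficient of $e^{i\xi x}$ in $\mathcal C(ae^{i\xi x})$ is $-\frac i4(1+A^2)|\xi|^{5/2}|a|^2a$.*

*Proof.* By homogeneity, translation and reflection, we may take $a=\xi=1$. Then $\zeta=v=\cos x$ and $H\zeta=Hv=\sin x$. Formulas (2.1) and (2.3) give
$$g^{(2)}=b^{(2)}=w^{(2)}=0,\quad w^{(3)}=\tfrac14\sin x,\quad p^{(2)}=\tfrac A2\cos2x,\quad p^{(3)}=\tfrac14(\cos x-\cos3x).$$
The first harmonics of $\mathcal N^{(3)}$ add up to $-\frac i4e^{ix}$. Those of the last term in (2.8) add up to $-\frac i2A^2\cos x$. ∎

## 3. Analytic norms and local well-posedness

For real $y$ and $\mu$, system (1.1) is invariant under the transformation
$$u^{y,\mu}(t,x)=e^{-2\mu}u\big(e^\mu t,e^{2\mu}(x+y)\big).$$
Let $F$ be any of the quantities above, and let $I=(m,n)\in\mathbb N^2$. We denote by $F_I$ the coefficient of $y^m\mu^n$ in the Taylor expansion of $F$ evaluated on $u^{y,\mu}$. Each equation above then holds with the subscript $I$, and multilinear terms expand as Cauchy products. Moreover,
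$$\partial F_I=(m+1)F_{I+(1,0)},\qquad (S-a+2m)F_I=(n+1)F_{I+(0,1)}.\tag{3.1}$$
The second identity is used only for $F=u,\tilde u,\zeta,H\zeta$, where $a=2$, and for $F=v,Hv$, where $a=1$.

We say that a solution has *radius* $s(t)$ if $\sum_Is(t)^{|I|}\|u_I(t)\|_{L^2}$ is locally bounded in $t$, and the Taylor series represents $u^{y,\mu}(t)$ for small $y,\mu$.

**Lemma 3.1.** *There is $c_0>0$ with the following property. Suppose that $s\le1$ and that, at time $t_0$, the Taylor series represents $u^{y,\mu}$ and*
$$\sum s^{|I|}\|u_I\|_{H^2}<\infty,\qquad \sum s^{|I|}\|(\alpha,v)_I\|_X\le c_0 .$$
*Then the solution continues to $[t_0,t_0+c_0s)$ with radius $3s/4$. If both sums are $O(\varepsilon)$, so is the sum defining the radius.*

*Proof.* We use the abstract Cauchy–Kovalevskaya theorem [22]. In a scale of Banach spaces indexed by $s'\le s$, suppose that $\mathcal G(0)=0$ and
$$\|\mathcal G(U)-\mathcal G(U')\|_{s''}\le C(s'-s'')^{-1}\|U-U'\|_{s'}$$
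on the ball of radius $2a$. Then data with $\|U\|_s\le a$ give a unique solution of $\dot U=\mathcal G(U)$ with $\|U\|_{s'}\le2a$ for times up to $c(s-s')$, where $c$ depends only on $C$.

Apply this to $\partial_t(\alpha,v)=(\partial w,-\alpha-\partial p)$, regarded as an equation for power series $U=\sum\mu^nU_n$. Use the norms
$$\sum_{m,n}\frac{s'^m s^n}{m!}\big(\|\partial^mU_n\|_X+\lambda\|\partial^mU_n\|_{H^1}\big).$$
By Lemma 2.1, the hypothesis holds on a small ball with constants independent of $\lambda>0$. Choose $\lambda$ so that the data lie in this ball; for the last assertion take $\lambda=1$. We then recover $\zeta$ and $\Lambda\psi$ by integrating (1.1) in time.

For small real $\mu$, the sum of the series is an analytic solution with data $u^{0,\mu}(t_0)$. By uniqueness it equals $u^{0,\mu}$, which identifies the coefficients. ∎

The same theorem, without the parameter $\mu$, gives the uniqueness statement of Theorem 1.1 for a solution which stays small in $X$.

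At $t=0$ we have $S=2x\partial$. So (1.3) and Lemma 3.1 give a solution of size $O(\varepsilon)$ on an interval $[0,2t_0]$, with $t_0\le1$ and a radius depending only on $\sigma$. Rescaling with $e^\mu=t_0$ changes only the constants in our theorems, and multiplies $W$ by a phase $1+O(\varepsilon^2)$. We may therefore assume $t_0=1$.

**Parameters.** Let $r_0=10r$, and let $\delta>0$ be a small absolute constant. Put
$$N=\lceil10/\delta\rceil,\qquad\beta=\frac{\delta}{10N},\qquad\vartheta(t)=\vartheta_0t^{-\beta},$$
where $\vartheta_0\le1$ is less than half the radius at $t=1$. Note that $\vartheta^{-10N}\lesssim t^\delta$. Constants *in exponents*, written $C$ or $c_i$, are absolute and do not depend on $\delta$ or $N$. Constants implied by $\lesssim$ may depend on $\sigma$ and $\delta$, but not on $t$, $A$, $\varepsilon$, or the parameters $K,T$ below.

**Norms.** For $K\ge1$ and a seminorm $Y$, set
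$$\omega_n=\vartheta^n\min(1,K2^{-n}),\qquad [F]_{Y,k}=\sum_I\omega_{|I|}(1+|I|)^k\|F_I\|_Y .$$
Operators such as $S$, cutoffs or $e^{it\Lambda}$, when written inside a bracket, act on each $F_I$. The factor involving $K$ serves only to make all sums finite. We have $\omega_{n+n'}\le\omega_n\omega_{n'}$, $\ \omega_n\le2\vartheta^{-1}\omega_{n+1}$ and $\dot\omega_n=-\beta n\,\omega_n/t$. In particular (3.1) gives
$$[\partial F]_{Y,k}+[SF]_{Y,k}\lesssim\vartheta^{-1}[F]_{Y,k+1}.\tag{3.2}$$

We constantly use the following *product rule*. In each term of a $d$-fold Cauchy product, distinguish an argument whose index has maximal length. A multilinear estimate then passes to the brackets at the cost of a factor $d^{k+1}$. The distinguished argument carries the weight $k$, and all the others carry the weight $0$. Interpolation inequalities also pass to the brackets, by Hölder's inequality.

Let $\mathcal M=[u]_{L^2,N}$, and let $\mathcal L$ be the sum of $[f]_{W^{r,\infty},N}$ over the four leaves $f$. Put $\eta=\sqrt\varepsilon$. At $t=1$, each bracket of $u$ that we use is $O(\varepsilon)$, uniformly in $K$.

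**Proposition 3.2 (A priori estimate).** *Let $\varepsilon$ be small. Suppose that the solution has radius $2\vartheta/3$ on $[1,T]$ and satisfies there*
$$\mathcal L\le\eta t^{-1/2},\qquad\mathcal M\le\eta t^\delta.\tag{3.3}$$
*Then $\mathcal L\lesssim\varepsilon t^{-1/2}$ and $\mathcal M\lesssim\varepsilon t^\delta$ on $[1,T]$.*

The radius assumption makes every bracket converge geometrically. All the quantities below are therefore finite, and may be absorbed or differentiated in time term by term.

Until the proof of Proposition 3.2 is complete we assume its hypotheses, and we write
$$\mathfrak m=\varepsilon+\sup_{[1,T]}t^{-\delta}\mathcal M\le2\eta .$$
By (3.2), (3.3) and interpolation between $L^2$ and $L^\infty$, every leaf satisfies
$$[f]_{W^{j,\infty},j'}\lesssim\eta t^{-1/2+\delta},\qquad[f]_{W^{j,20},j'}\lesssim\eta t^{-11/25}\qquad(j+j'<N).\tag{3.4}$$
Hence the series in Lemma 2.1 and in (2.9) converge in the brackets. In those estimates, three undistinguished arguments contribute $\eta^3t^{-33/25}$, and five contribute $\eta^5t^{-11/5}$.

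## 4. Control of the Kelvin–Helmholtz instability

Set $R=t^{1-\delta}$ and $\chi^c=1-\chi(x/R)$. We use repeatedly that $H$ commutes with $x\partial$.

### 4.1 Decay of the velocity near the origin

**Lemma 4.1.** *For each fixed $\lambda$, we have $[(v,Hv)]_{W^{r,\infty}(|x|\le\lambda R),0}\lesssim\eta t^{-13/10}$.*

*Proof.* Since $t\partial_t=S-2x\partial$, system (1.1) gives, for each index $I$,
$$Hv=t^{-1}(S-2x\partial)\zeta-w^{\ge2},\qquad\partial\zeta=-t^{-1}(S-2x\partial)v-\partial p.$$
Apply $H$ to obtain two more identities, and differentiate all four. Write
$$\mathbf V=(v,Hv,\partial\zeta,|D|\zeta),\qquad\mathbf Q=(w^{(2)},Hw^{(2)},\partial p^{(2)},|D|p^{(2)}),\qquad|\cdot|_j=[\cdot]_{W^{j,\infty}(|x|\le\lambda R),0}.$$
The terms $t^{-1}Sf$ and $t^{-1}\partial^jf$, with $f$ a leaf, are bounded by (3.4). Terms of degree at least three are bounded by Lemma 2.1 with $Y=X$, together with (3.2). For $j\le N/2$ this gives
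$$|\mathbf V|_j\lesssim t^{-\delta}|\mathbf V|_{j+1}+\eta t^{-13/10}+|\mathbf Q|_j .$$
Iterating $n_0=\lceil1/\delta\rceil$ times, we obtain $|\mathbf V|_j\lesssim\eta t^{-13/10}+|\mathbf Q|_{j+n_0}$.

By (2.5), the last term is $O(\eta t^{-1+C\delta})$, and so is $|\mathbf V|_j$, for every fixed $\lambda$. Each tree in $\mathbf Q$ has a velocity leaf. Inserting this first bound into (2.6) improves the bound on $\mathbf Q$ to $O(\eta t^{-3/2+C\delta})$, which proves the lemma. Fewer than $N/2$ derivatives have been used. ∎

Consider a coefficient $a$ from Lemma 2.3, summed over the indices of its leaves with the weights $\omega$. By (2.5), (2.6) and Lemma 4.1, its size is as follows.

| Case | in $W^{1,\infty}(\mathbb R)$ | in $W^{1,\infty}([-4R,4R])$ |
|---|---|---|
| (i) | $\eta t^{-1/2}$ | $\eta t^{-5/4}$ |
| (ii) | $\eta t^{-1}$ | not needed |
| (iii) | $\eta t^{-1}$ | $\eta t^{-5/2}$ |

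We combine these bounds with the elementary inequality, valid for $0\le s\le1$,
$$\|a\,\partial^jG\|_{H^s}\lesssim\|a\|_{W^{1,\infty}([-4R,4R])}\|G\|_{H^{s+j}}+\|a\|_{W^{1,\infty}}\|\chi^cG\|_{H^{s+j}}.\tag{4.1}$$

### 4.2 The estimate of highest order

**Proposition 4.2.** *With $k=N+r_0$, we have $[u]_{L^2,k}\lesssim\mathfrak m\,t^{C\delta}$.*

*Proof.* Define
$$\mathcal E=[u]_{H^{1/2},k}+t^{-1}[\zeta]_{L^2,k+1},\qquad\mathcal D=[u]_{H^{1/2},k+1}+t^{-1}[\zeta]_{L^2,k+2}.$$
The shrinking of $\vartheta$ will provide a damping term $\mathcal D/t$. The second term of $\mathcal D$ is there because $\partial p$ loses *two* derivatives of $\zeta$. By (3.2),
$$[u]_{H^{3/2},k}+[Su]_{H^{1/2},k}\lesssim\vartheta^{-1}\mathcal D,\qquad[\zeta]_{H^2,k}\lesssim\vartheta^{-2}t\,\mathcal D.\tag{4.2}$$
Below, $\Pi$ stands for either $\Pi_\pm$, and we sum over both signs. Commuting $\partial$ with $\chi^c$ produces a factor $O(1/R)$, and such terms are included in the stated bounds. We use the frequency cutoffs
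$$P=\chi(t^{-4\delta}D),\qquad P'=1-\chi(8t^{-4\delta}D).$$

*Step 1: the first equation.* Let $\mathcal B=[w^{\ge2}]_{L^2,k+1}$ and $\mathcal O_1=[\chi^c\partial\Pi\zeta]_{L^2,k+1}$. The identity $2x\partial\Pi\zeta_I=\Pi(S\zeta_I-tw_I)$ gives $\mathcal O_1\lesssim t^{2\delta}(\mathcal D+\mathcal B)$.

To estimate $\mathcal B$, use Lemma 2.3 in degrees at most five and Lemma 2.1 in higher degrees. Only the terms $a\,\partial\Pi\zeta$ of case (i) need to be split between the two regions. We find
$$\mathcal B\lesssim\eta t^{-1/2}(\mathcal D+\mathcal O_1)+\eta\,(t^{-5/4}+t^{-11/5})\,\vartheta^{-1}t\,\mathcal D .$$
Since $\eta$ is small, it follows that
$$\mathcal B\lesssim\eta t^{-1/5}\mathcal D,\qquad\mathcal O_1\lesssim t^{2\delta}\mathcal D.\tag{4.3}$$

*Step 2: short waves far from the origin.* Let
$$\mathcal O_2=[\chi^c\Pi P'\zeta]_{H^{3/2},k}+[\chi^c\Pi P'v]_{H^1,k},\qquad\mathcal X=[\mathcal N]_{H^{1/2},k}.$$
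We claim that
$$\mathcal O_2\lesssim t^{-1+2\delta}\mathcal D+t^\delta\mathcal X.\tag{4.4}$$
Let $M_0$ be a multiplier which vanishes for $|\xi|\le t^{4\delta}/8$ and satisfies $|M_0|+|\xi M_0'|\lesssim|\xi|^{1/2-s}$, where $s\in\{0,\frac12\}$. Put $M_j=(\Lambda\partial^{-1})^jM_0$. Equation (1.2) gives
$$\partial M_ju_I=\frac{it}{2x}\,\partial M_{j+1}u_I+\frac1{2x}\Big(M_j(Su_I-t\mathcal N_I)-2(\xi M_j')(D)u_I\Big).$$
On the support of $\chi^c$ we have $t/|x|\le t^\delta$, whereas each passage from $M_j$ to $M_{j+1}$ gains $t^{-2\delta}$. The functions $\chi^c(R/x)^j$ are bounded multipliers on $H^s$. Iterating $n_0$ times, we obtain
$$\|\chi^c\partial M_0u_I\|_{H^s}\lesssim R^{-1}\|(Su_I,u_I,t\mathcal N_I)\|_{H^{1/2}}+t^{-1}\|u_I\|_{H^{3/2}}.$$
Use this with $M_0=\Pi P'$ and $M_0=\partial^{-1}\Pi P'$ for $s=\frac12$, and with $\Lambda$ times these operators for $s=0$. Since $\zeta=\operatorname{Re}u$ and $Hv=\Lambda\operatorname{Im}u$, the claim follows from (4.2).

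*Step 3: two derivatives of $\zeta$ far from the origin.* Let $\mathcal O_3=[\chi^c\Pi\zeta]_{H^2,k}$. We have
$$2x\,\partial^2\Pi\zeta_I=\partial\Pi(S-2)\zeta_I-t\,\partial\Pi Hv_I-t\,\partial\Pi w^{\ge2}_I .$$
Multiply by $\chi^c/2x$. By (3.2), the first term contributes $R^{-1}\vartheta^{-1}\mathcal O_1$ and the third contributes $t^\delta\vartheta^{-1}\mathcal B$. Splitting $v$ with $P'$, we see that the second contributes $t^\delta(\mathcal O_2+t^{4\delta}\mathcal E)$. By (4.3),
$$\mathcal O_3\lesssim t^{C\delta}\big(\mathcal E+\mathcal O_2+t^{-1/5}\mathcal D\big).\tag{4.5}$$

*Step 4: the nonlinearity.* By Lemma 2.1, (2.9), (3.4) and (4.2), the terms of degree at least six in $\mathcal N$ and in $P\tilde{\mathcal N}$ contribute $O(\eta t^{-1-\delta}\mathcal D)$ to $[\cdot]_{H^{1/2},k}$. For the other terms at low frequency, the last bound in (2.5) gives
$$\begin{aligned}[P\mathcal N]_{H^{1/2},k}&\lesssim\eta t^{-1/2+C\delta}\mathcal E+\eta t^{-1-\delta}\mathcal D,\\ [P\tilde{\mathcal N}]_{H^{1/2},k}&\lesssim\eta t^{-1+C\delta}\mathcal E+\eta t^{-1-\delta}\mathcal D,\\ [PB]_{H^{1/2},j}+t[(\partial_tP)B]_{H^{1/2},j}&\lesssim\eta t^{-1/2+C\delta}[u]_{H^{1/2},j}\qquad(j=k,k+1).\end{aligned}\tag{4.6}$$

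It remains to bound $\mathcal X'=[(1-P)\mathcal N]_{H^{1/2},k}$. For this we estimate $(1-P)w^{(d)}$ in $H^{1/2}$ and $(1-P)p^{(d)}$ in $H^1$, for $2\le d\le5$, using Lemma 2.3.

The remainders contribute $O(\eta t^{-2}\mathcal E)$, because they are bounded in $H^{n_0+1}$ and $1-P$ then gains $t^{-4\delta n_0}$. The same bound holds for the terms $a\,\partial^j\Pi(1-P')f$, since only frequencies of $a$ larger than $t^{4\delta}/2$ contribute to them. In cases (i) and (ii) we may thus replace $f$ by $P'f$. By (4.1), (4.2) and the table:

- case (i) contributes $\eta t^{-5/4}\vartheta^{-1}\mathcal D+\eta t^{-1/2}\mathcal O_2$;
- case (ii) contributes $\eta t^{-1}[P'v]_{H^{1/2},k}\lesssim\eta t^{-1-2\delta}\vartheta^{-1}\mathcal D$;
- case (iii) contributes $\eta t^{-3/2}\vartheta^{-2}\mathcal D+\eta t^{-1}\mathcal O_3$.

Insert (4.4) and (4.5), and use $\mathcal X\le\mathcal X'+[P\mathcal N]_{H^{1/2},k}$ with (4.6). The term $\eta t^{-1/2+C\delta}\mathcal X'$ which appears is absorbed, and we conclude that
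$$\mathcal X'\lesssim\eta t^{-1-\delta}\mathcal D+\eta t^{-1+C\delta}\mathcal E.\tag{4.7}$$

*Step 5: the energy inequality.* The function $u^*=u+PB$ satisfies
$$(\partial_t+i\Lambda)u^*=(1-P)\mathcal N+P\tilde{\mathcal N}+(\partial_tP)B .$$
By (4.6), the quantity $\mathcal E^*=[u^*]_{H^{1/2},k}+\frac\beta{4t}[\zeta]_{L^2,k+1}$ is comparable to $\mathcal E$. We differentiate it using three facts:

- $e^{it\Lambda}$ is unitary;
- $\dot\omega_n=-\beta n\,\omega_n/t$;
- $\partial_t\zeta=w$, with $[w]_{L^2,k+1}\le[u]_{H^{1/2},k+1}+\mathcal B$.

The factor $\beta/4$ allows the damping of $u^*$ to absorb the linear part of $w$. For small $\eta$, estimates (4.3), (4.6) and (4.7) give
$$\frac{d\mathcal E^*}{dt}+\frac{\beta^2}{8t}\mathcal D\lesssim t^{-1+C\delta}\mathcal E .$$
For $0<\lambda\le1$ we have $(1+n)^k\le\lambda(1+n)^{k+1}+\lambda^{-r_0-2}(1+n)^{N-2}$. With (3.2), this yields
$$\mathcal E\lesssim\lambda\mathcal D+\lambda^{-r_0-2}\vartheta^{-1}\mathcal M .$$
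Take for $\lambda$ a small multiple of $t^{-C\delta}$, so that the term in $\mathcal D$ is absorbed. Then $d\mathcal E^*/dt\lesssim\mathfrak m\,t^{-1+C\delta}$, with a larger absolute constant $C$. Integration in time proves the proposition. ∎

## 5. Decomposition of the flow; proof of the theorems

### 5.1 Linear and cubic asymptotics

Define
$$\|h\|_\Sigma=\|h\|_{H^{r+3}}+\|x\partial h\|_{H^{r+3}},\qquad\|\varphi\|_Z=\sup_\xi|\xi|^{3/4}\langle\xi\rangle^{r+1}|\varphi(\xi)|.$$
Let $\Sigma'$ be the dual of $\Sigma$ for the $L^2$ pairing. Fix $\varphi_0\in C_c^\infty$ with integral one, and for $0<\ell\le1$ set
$$\widehat{Q_\ell h}(\xi)=\big(\chi(\ell\xi)-\chi(\xi/\ell)\big)\int\hat h(e^{\ell s}\xi)\varphi_0(s)\,ds.$$
These operators are uniformly bounded for the norms $\Sigma$ and $Z$. The function $|\xi|^{1/2}\langle\xi\rangle^{r+3}\hat h$ belongs to $H^1\subset C^{1/2}$ in the variable $\log|\xi|$, with norm $\lesssim\|h\|_\Sigma$. Therefore
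$$\|\mathcal F(1-Q_\ell)h\|_Z+\|\mathcal F\ell\partial_\ell Q_\ell h\|_Z\lesssim\ell^{1/4}\|h\|_\Sigma,\qquad\|\mathcal FQ_\ell h\|_Z\lesssim\ell^{-C}\|h\|_{\Sigma'}.\tag{5.1}$$

Put $\Phi=-t^2/(4|x|)$ and $\xi_0=\partial\Phi=t^2/(4x|x|)$, and define
$$\mathcal U\varphi(x)=\sqrt{2/(\pi t)}\;e^{i(\Phi+\pi/4)}|\xi_0|^{3/4}\varphi(\xi_0).$$
The map $\mathcal U$ is an isometry from $L^2(d\xi/2\pi)$ to $L^2(dx)$.

**Lemma 5.1.** *There is $c_1>0$ such that, for $t\ge1$ and every leaf $f$ of $e^{-it\Lambda}h$,*
$$\|f\|_{W^{r,\infty}}\lesssim t^{-1/2}\|\hat h\|_Z+t^{-1/2-c_1}\|h\|_\Sigma,\qquad\|e^{-it\Lambda}h-\mathcal U\hat h\|_{L^\infty}\lesssim t^{-1/2-c_1}\|h\|_\Sigma,\tag{5.2}$$
$$\big\|e^{it\Lambda}\mathcal C(e^{-it\Lambda}h)+i\kappa t^{-1}\mathcal F^{-1}(\xi^4|\hat h|^2\hat h)\big\|_{\Sigma'}\lesssim t^{-1-c_1}\|h\|_\Sigma^3.\tag{5.3}$$

*Proof.* Normalize $\|h\|_\Sigma=1$. For a dyadic piece $h_\lambda$ at frequency $\lambda$, van der Corput's lemma gives
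$$\|e^{-it\Lambda}h_\lambda\|_{L^\infty}\lesssim t^{-1/2}\lambda^{3/4}\|h_\lambda\|_{L^1}\lesssim t^{-1/2}\lambda^{1/4}\|h_\lambda\|_{L^2}^{1/2}\|(h_\lambda,x\partial h_\lambda)\|_{L^2}^{1/2}.$$
Summing over $\lambda$, the leaves of $e^{-it\Lambda}h$ are $O(t^{-1/2})$ in $W^{r,\infty}$. Those of $e^{-it\Lambda}(1-Q_\ell)h$ are $O(t^{-1/2}\ell^{1/4})$.

The function $\widehat{Q_\ell h}$ is supported in $\ell\le|\xi|\le2/\ell$, and each of its derivatives is bounded by a power of $\ell^{-1}$. For any of the homogeneous multipliers $M$ we use, stationary phase gives
$$\|Me^{-it\Lambda}Q_\ell h-\mathcal U(M\widehat{Q_\ell h})\|_{H^{r+1}}\lesssim t^{-1}\ell^{-C}.\tag{5.4}$$
Indeed, the error and its derivatives are $O(t^{-3/2}\ell^{-C})$ for $|x|\le Ct\ell^{-1/2}$, and they decay rapidly outside this set. Taking $\ell=t^{-c}$ with $c$ small, and using (5.1), we obtain (5.2).

For (5.3), pair with a function $\varphi$ such that $\|\varphi\|_\Sigma=1$. Recall that $\mathcal C$ is a linear combination of terms $MT$, where $|M|$ is $|\xi|^{1/2}$ or $|\xi|$. We first replace $h$ and $\varphi$ by $Q_\ell h$ and $Q_\ell\varphi$. This costs $O(t^{-1}\ell^{1/4})$, for the following reasons.

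- A leaf coming from $(1-Q_\ell)h$ is placed in $W^{r,\infty}$ in (2.5).
- We have $\|T\|_{L^2}\lesssim t^{-1}$, and $\|M^*(1-Q_\ell)\varphi\|_{L^2}\lesssim\ell^{1/4}$ by (5.1).
- The pairing of $\xi^4|\hat h|^2\hat h$ with $\hat\varphi$ is bounded by the product of the four $Z$ norms.

Now move $M$ onto the test function, and apply (5.4) to it and to the three leaves. We are left with products of functions $e^{ij\Phi}a(x/t)$. Here $a$ is supported where $\ell^{1/2}\lesssim|x/t|\lesssim\ell^{-1/2}$, and its derivatives are bounded by powers of $\ell^{-1}$.

On such a function, $\partial$ and $|D|$ act as multiplication by $ij\xi_0$ and $|j\xi_0|$, up to $O(t^{-1/2}\ell^{-C})$ in $H^r$. For $j=0$ this follows by scaling. For $j\ne0$ it holds because, by nonstationary phase, $H$ acts as $-i\operatorname{sgn}(jx)$ up to a negligible error.

Each tree is thus evaluated as on a plane wave of wavenumber $\xi_0$ and amplitude $\mathcal U\widehat{Q_\ell h}$. The harmonics $e^{ij\Phi}$ with $j\neq1$ disappear from the pairing after an integration by parts. All the errors in these steps are $O(t^{-2}\ell^{-C})$. By Lemma 2.4, the remaining harmonic is
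$$-\frac i4(1+A^2)|\xi_0|^{5/2}\,\big|\mathcal U\widehat{Q_\ell h}\big|^2\,\mathcal U\widehat{Q_\ell h}=-\frac{i\kappa}t\,\mathcal U\big(\xi^4|\widehat{Q_\ell h}|^2\widehat{Q_\ell h}\big).$$
Since $\mathcal U$ is an isometry, (5.3) follows on taking $\ell=t^{-c}$ with $c$ small. ∎

By polarization, (5.3) also holds for the associated symmetric real-trilinear forms. It therefore passes to the brackets.

### 5.2 Proof of Proposition 3.2

Let $h=e^{it\Lambda}\tilde u$, and write
$$\tilde{\mathcal N}=\mathcal C(\tilde u)+\mathcal Q,\qquad \mathcal Q=\tilde{\mathcal N}^{\ge4}+\mathcal C(u)-\mathcal C(\tilde u).$$
Proposition 4.2 leaves $r_0$ derivatives to spare at weight $N$. Together with (2.5), (2.9), (3.2) and (3.4), it gives
$$[B]_{H^{r+3},N+1}\lesssim\eta\mathfrak m t^{-1/2+C\delta},\quad[\tilde{\mathcal N}]_{H^{r+3},N}\lesssim\eta\mathfrak m t^{-1+C\delta},\quad[\mathcal Q]_{L^2,N}+[\tilde{\mathcal N}^{\ge4}]_{L^2,N}\lesssim\eta\mathfrak m t^{-5/4}.\tag{5.5}$$
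Since $2x\partial h_I=e^{it\Lambda}(S\tilde u_I-t\tilde{\mathcal N}_I)$, we deduce that
$$[h]_{\Sigma,N}\lesssim\mathfrak m\,t^{C\delta}.\tag{5.6}$$

**The asymptotic equation.** Put $\Gamma_I=\mathcal FQ_\ell h_I$, where $\ell=t^{-c_2}$ and $c_2$ is small compared with $c_1$. We claim that
$$\partial_t\Gamma_I=-\frac{i\kappa}t\,\xi^4\!\!\sum_{I_1+I_2+I_3=I}\!\!\Gamma_{I_1}\Gamma_{I_2}\overline{\Gamma_{I_3}}+e_I,\qquad[e]_{Z,N}\lesssim\mathfrak m\,t^{-1-c_3}.\tag{5.7}$$
There are three sources of error.

- By (5.1), the term $(\partial_tQ_\ell)h$ contributes $t^{-1}\ell^{1/4}[h]_{\Sigma,N}$.
- The error in (5.3) and the term $\mathcal Q$ contribute $\ell^{-C}\big(t^{-1-c_1}[h]_{\Sigma,N}^3+\mathfrak mt^{-5/4}\big)$.
- The map $(\hat h_1,\hat h_2,\hat h_3)\mapsto\xi^4\hat h_1\hat h_2\overline{\hat h_3}$ is bounded both on $\mathcal F\Sigma$ and on $Z$. By (5.1), removing $Q_\ell$ from this term and replacing $\hat h$ by $\Gamma$ costs $t^{-1}\ell^{1/4}[h]^3_{\Sigma,N}$.

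The claim follows from (5.6) when $\delta$ is small compared with $c_1$ and $c_2$. This is the last condition on $\delta$, and it involves only absolute constants.

For $I=0$, the cubic term in (5.7) does not affect $|\Gamma_0|$, so $\|\Gamma_0\|_Z\lesssim\mathfrak m$. Let $\mathcal Z$ be the part of $[\Gamma]_{Z,N}$ with $I\ne0$. In each cubic term contributing to $\mathcal Z$, the distinguished index is nonzero. Hence
$$\frac{d\mathcal Z}{dt}\le-\frac\beta t\mathcal Z+\frac{C'}t(\mathfrak m+\mathcal Z)^2\mathcal Z+C'\mathfrak m\,t^{-1-c_3},$$
where $C'$ is independent of $\varepsilon$ and $K$. Since $\mathcal Z(1)=0$ and $\mathfrak m$ is small, a continuity argument gives $\mathcal Z\lesssim\mathfrak m$. By (5.1) and (5.6),
$$[\hat h]_{Z,N}\lesssim\mathfrak m.\tag{5.8}$$

**Decay.** By (5.2), (5.6) and (5.8), the leaves of $\tilde u$ are $O(\mathfrak mt^{-1/2})$ in $[\cdot]_{W^{r,\infty},N}$. They differ from the leaves of $u$ by quadratic trees. Interpolating between (3.3) and Proposition 4.2 gives $[f]_{W^{2r,\infty},N}\lesssim\eta t^{-1/4+C\delta}$ for every leaf $f$ of $u$. By (2.5), the quadratic trees therefore contribute $O(\eta^2t^{-3/4+C\delta})$. Since $\eta^2=\varepsilon\le\mathfrak m$, we obtain
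$$\mathcal L\lesssim\mathfrak m\,t^{-1/2}.$$

**The $L^2$ norm.** We have $\|h_I\|_{H^{r+1/2}}\lesssim\|h_I\|_{L^2}+\|\hat h_I\|_Z$. So (5.5) and (5.8) give $[u]_{H^{r+1/2},N}\lesssim\mathfrak mt^\delta$. By (2.5), (3.3) and (5.5),
$$\frac d{dt}[\tilde u]_{L^2,N}\le[\tilde{\mathcal N}]_{L^2,N}\lesssim\mathcal L^2[u]_{H^{r+1/2},N}+\eta\mathfrak mt^{-5/4}\lesssim\eta\mathfrak m\,t^{-1+\delta}.$$
Integrating, and returning from $\tilde u$ to $u$, we find $\mathfrak m\lesssim\varepsilon+\eta\mathfrak m$. Hence $\mathfrak m\lesssim\varepsilon$, which proves Proposition 3.2. ∎

### 5.3 Completion of the proofs

*Proof of Theorem 1.1.* Let $T>1$ be the supremum of the times up to which the solution exists with radius $2\vartheta/3$. For fixed $K$, the quantities $\mathcal L$ and $\mathcal M$ are continuous on $[1,T)$ and are $O(\varepsilon)$ at $t=1$. By Proposition 3.2, the bounds (3.3) and their improvements hold on all of $[1,T)$. They are uniform in $K$, so they persist as $K\to\infty$, that is, with $\omega_n=\vartheta^n$.

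By (3.2) and (3.4), Lemma 3.1 now applies at every $t_0\in[1,T)$ with $s=\vartheta(t_0)$. It continues the solution for a time $c_0\vartheta(t_0)$, with radius $3\vartheta(t_0)/4$. Hence $T=\infty$.

The bound on $\mathcal M$ gives holomorphy in the strip $|\operatorname{Im}x|<\vartheta(t)$, and $\beta<1/100$. The bound on $\mathcal L$ gives the decay of $\zeta$, $\alpha$, $v$ and $Hv$. The decay of $w^{\ge2}$ follows from (2.5), Lemma 2.1 and (3.4). ∎

*Proof of Theorem 1.2.* Let $\Theta=\kappa\xi^4\int_1^t|\Gamma_0|^2\,ds/s$. By (5.7), $\Gamma_0e^{i\Theta}$ converges in $Z$ at the rate $\varepsilon t^{-c_3}$, to a limit $W'$. Consequently $\Theta-\kappa\xi^4|W'|^2\log t$ converges uniformly, at the rate $\varepsilon^2t^{-c_3}$. Absorb its limit into the phase of $W'$, and call the result $W$. By (5.1) and (5.6), for some $c>0$,
$$\big\|\hat h(t)-We^{-i\kappa\xi^4|W|^2\log t}\big\|_Z\lesssim\varepsilon t^{-c}.\tag{5.9}$$
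By (2.5) and (2.7), $\|B\|_{L^\infty}\lesssim\varepsilon^2t^{-1}$. The asymptotic formula now follows from (5.2) and (5.9).

Finally, (5.5) and the local theory give $\|h(t)-u^0\|_{H^{r+3}}\lesssim\varepsilon^{3/2}t^{C\delta}$. We also have $\|\hat f\|_Z^2\lesssim\|f\|_{H^{r+3}}\|f\|_\Sigma$. With (5.6), this yields $\|\hat h(t)-\hat u^0\|_Z\lesssim\varepsilon^{5/4}t^{C\delta}$. Choosing $t=1/\varepsilon$ in this bound and in (5.9), we obtain $\|W-\hat u^0\|_Z\lesssim\varepsilon^{1+c}$, after decreasing $c$. ∎

### 5.4 Discussion

Some analyticity of the data is unavoidable when $A<1$ [18]. We have not proved that analyticity in a widening region is necessary, but Theorem 1.2 suggests it. The time integral of the linear shear at a fixed point $x$ is of order $\varepsilon|x|^{1/2}$. Heuristically, data which are analytic only in a strip of fixed width should then break down at times of order $\varepsilon^{-2}$.

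In finite depth the field $S$ is not available, and small solitary waves exist away from the critical depth ratio. Whether a global theory holds at the critical ratio studied in [11] remains open.
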